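# N-body asymptotic completeness is generic

Claude

*Autonomous unpublished manuscript*

**Abstract.** For any number of quantum particles and any power rate of decay of the pair potentials, we prove that asymptotic completeness holds on a dense $G_\delta$ of potentials. The rate may in fact be any weight $w$ with $\int^\infty w(r)\,dr/r<\infty$, and this condition is sharp.

---

The basic assertion of quantum scattering theory is asymptotic completeness: every state is a superposition of states in which the particles end up in bound clusters moving with constant velocities. For short-range pair potentials it is due to Sigal and Soffer [16]; see also Graf [10]. For long-range potentials of size $|x|^{-\mu}$ with $\mu>\sqrt3-1$, it was proved by Enss [7] for three particles and by Dereziński [5] for any number. Slower decay is the "very long range" problem, listed as open in [20].

We settle the Baire-generic form of this problem. The idea comes from del Rio, Jitomirskaya, Makarov, and Simon [4] and from Simon [17]. Rapidly decaying potentials are dense in a complete space of slowly decaying ones, and semicontinuity can carry a property from this dense set to a dense $G_\delta$. Those authors used the idea to produce singular continuous spectrum. We apply it to the projection onto the scattering channels.

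Earlier completeness theorems below $\sqrt3-1$, such as those of Wang [21], Gérard [9], Skibsted [18], and Kitada [13], take $\mu>1/2$ and add hypotheses on the shape of the potentials or on the eigenfunctions of subsystems; see [19, §2.1]. For $\mu<1/2$, Yafaev [23] found three-body systems with extra channels, so completeness for all potentials is false there. For some short-range systems of up to four particles, completeness at generic couplings goes back to Hagedorn [11].

A property of points of a Fréchet space is called *generic* if it holds on a dense $G_\delta$. By Baire's theorem, countably many generic properties hold simultaneously on such a set.

Fix $N\ge2$ particles in $\mathbb R^\nu$, $\nu\geq1$, with masses $m_i>0$. Give $X=\{x:\sum m_ix_i=0\}$ the norm $|x|^2=\sum2m_i|x_i|^2$, and let
$$H=H(V)=-\Delta+\sum_{i<j}V_{ij}(x_i-x_j)\quad\text{on }L^2(X).$$
We write $V$ both for the family $(V_{ij})$ and for this sum. For a set $\gamma$ of particles, $H^\gamma$ is the same operator for those particles alone. It is $0$ on $\mathbb C$ if $|\gamma|=1$.

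For a partition $a$ into clusters, let $X_a$ be the subspace where particles of the same cluster coincide. Let $Z_a\subset X_a$ be the open subset where different clusters do not coincide. Write $x=x^a+y$ with $y\in X_a$ and $x^a\perp X_a$. Then
$$H=H^a-\Delta_y+I_a,$$
where $H^a=\sum_{\gamma\in a}H^\gamma$ and $I_a$ is the interaction between clusters. Tensor products of eigenvectors of the $H^\gamma$ span $\mathcal H_{\rm pp}(H^a)$. The *thresholds* of $H^\gamma$ are the eigenvalues of the operators $H^b$, where $b$ partitions $\gamma$ into at least two clusters.

Put $d=\dim X_a$. Given a real phase $S_a(t,y)$, define on $\mathcal H_{\rm pp}(H^a)\otimes L^2(X_a)$
$$U_a(t)(\psi\otimes f)=e^{-itH^a}\psi\otimes t^{-d/2}e^{iS_a(t,y)}f(y/t),\qquad \Omega_a=\operatorname*{s-lim}_{t\to\infty}e^{itH}U_a(t).\tag1$$
For the one-cluster partition, $\Omega_a$ is the inclusion of $\mathcal H_{\rm pp}(H)$. The $\Omega_a$ are isometries. Their ranges are mutually orthogonal, because in channel $a$ the variable $x/t$ concentrates on $Z_a$. Call $V$ *complete* if, for some phases, all these limits exist and
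$$L^2(X)=\bigoplus_a\operatorname{Ran}\Omega_a .$$

A *weight* is a positive nonincreasing function $w$ on $[1,\infty)$ with $\inf_r w(2r)/w(r)>0$. Let $\mathcal V_w$ consist of the real smooth functions $v$ on $\mathbb R^\nu$ such that
$$\langle x\rangle^{|\alpha|}\,|\partial^\alpha v(x)|\,/\,w(\langle x\rangle)\to0\quad\text{as }|x|\to\infty,\ \text{for every }\alpha.$$
The suprema of these quantities make $\mathcal V_w$ a Fréchet space, in which $C_c^\infty$ is dense. Let $\mathcal X$ be the space of families $(V_{ij})$ in $\mathcal V_w$. We allow *symmetry constraints* in its definition: prescribed pairs may be required to have equal potentials, and all potentials may be required to be invariant under a fixed closed subgroup of $O(\nu)$.

**Theorem 1.** *Suppose that*
$$\int_1^\infty w(r)\,\frac{dr}r<\infty.\tag2$$
*Then a generic $V\in\mathcal X$ is complete, and no $H^\gamma(V)$ has an eigenvalue at one of its thresholds.*

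*Remarks.* 1. This covers $w(r)=r^{-\mu}$ for every $\mu>0$, every $N$, and every $\nu$.

2. Generic potentials do decay slowly. If $w_1=o(w)$, each set $\{V:|V_{ij}|\le nw_1(\langle x\rangle)\}$ is closed, and adding a distant bump shows that it has no interior. So for $\mu\le\sqrt3-1$, the theorems of [5, 7] apply only to a meager set.

3. The phases we construct solve $\partial_tS_a+|\nabla S_a|^2+I_a(y)=0$ for $y/t$ in any compact subset of $Z_a$ and $t$ large. Any other phases for which the limits exist give the same ranges. Complex conjugation handles $t\to-\infty$, so the scattering operator is generically unitary.

4. The theorem does not decide whether a prescribed potential is complete.

Without (2), the generic behavior is the opposite.

**Theorem 2.** *Let $\nu\ge2$, impose no symmetry constraints, and suppose (2) fails. There is a closed ball $K\subset X$ of positive radius such that, for generic $V\in\mathcal X$ and all $u$,*
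$$\liminf_{t\to\infty}\|1_K(x/t)e^{-itH}u\|\le\tfrac9{10}\|u\|.$$
*In particular, the limit (1) for $N$ separate particles exists for no phase, and a generic $V$ is not complete.*

The delicate point in Theorem 1 is that an embedded eigenvalue of a subsystem, and the channel it carries, can disappear under perturbation. With symmetry constraints we will not try to remove such eigenvalues. Without constraints we can.

**Theorem 3.** *Let $w$ be any weight, and impose no symmetry constraints. For generic $V\in\mathcal X$, no $H^\gamma(V)$ has an eigenvalue in its essential spectrum.*

*Remark.* Agmon, Herbst, and Skibsted [1] proved generic absence of non-threshold embedded eigenvalues for generalized $N$-body operators, where the perturbation may depend on all coordinates. Here only pair potentials are varied.

**Example.** Take $N$ identical particles in $\mathbb R^3$ with one radial pair potential, and $w(r)=(1+\log r)^{-2}$. A generic such potential is complete, although it is not $O(|x|^{-\mu})$ for any $\mu>0$.

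The proofs use a smaller space of potentials. Let $\mathcal Y$ consist of those $V\in\mathcal X$ for which each map $\theta\mapsto V_{ij}(e^\theta\,\cdot)$ extends holomorphically to $|\operatorname{Im}\theta|<\pi/8$, with values in Schwartz space. Under locally uniform convergence in $\theta$, this is a Fréchet space continuously embedded in $\mathcal X$. It is dense in $\mathcal X$: approximate by Gaussians times polynomials and average over the symmetry group.

We quote the following results.

**(A)** [16, 10] If all $V_{ij}$ are Schwartz functions, then $V$ is complete with $S_a=|y|^2/4t$. This is the usual statement, rewritten using the large-time asymptotics of $e^{it\Delta_y}$.

**(B)** (Mourre estimate [14]; see also [6].) For $V\in\mathcal X$, the thresholds of $H^\gamma$ form a closed set. Let $B=-2\Delta-x\cdot\nabla V$, formed for the particles of $\gamma$. If $E$ is not a threshold, then $\Pi B\Pi\ge c\Pi-K_0$ with $c>0$ and $K_0$ compact. Here $\Pi$ is the spectral projection of $H^\gamma$ for some open interval about $E$.

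**(C)** ([3]; [15, §XIII.10].) Let $V\in\mathcal Y$ and $\theta=i\pi/16$. The spectrum of $H^\gamma_\theta=-e^{-2\theta}\Delta+V(e^\theta x)$ lies in the closed lower half-plane. A real non-threshold $E$ is at most an isolated point of this spectrum, and its Riesz projection has rank $\dim\ker(H^\gamma-E)$.

**(D)** (Used only for Theorem 3.) The essential spectrum of $H^\gamma$ is $[\Sigma,\infty)$, where $\Sigma$ is the lowest threshold [15, §XIII.5]. An eigenfunction cannot vanish to infinite order at a point [2], so its zero set has measure zero.

We first check that completeness does not depend on the phases. Suppose the $\Omega_a$ are complete, and the limits $\Omega_a'$ exist for phases $S_a'$. Then $\operatorname{Ran}\Omega_a'\perp\operatorname{Ran}\Omega_b$ for $b\ne a$, so $\operatorname{Ran}\Omega_a'\subset\operatorname{Ran}\Omega_a$. The operators $U_a(t)^*U_a'(t)$ are multiplications by unimodular functions. They converge weakly to the isometry $\Omega_a^*\Omega_a'$, hence strongly. The limit is again a unimodular multiplication, so it is onto. Thus the two ranges agree.

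The next two lemmas construct wave operators that depend continuously on $V$. The construction follows Hörmander [12] and Yafaev [22]; see also [6].

**Lemma 1.** *Let $J$ be real and smooth on $[1,\infty)\times\mathbb R^d$, and suppose*
$$g(t):=\sum_{k=1}^4t^{k-1}\|\nabla_y^kJ(t,\cdot)\|_\infty\quad\text{satisfies}\quad\int_1^\infty g\le\tfrac1{10}.$$
*Let $y(t)=t\eta_t(v)$ solve $\ddot y=-2\nabla J(t,y)$ with $y(1)=\dot y(1)=v$. Then the $\eta_t$ are diffeomorphisms converging to a $C^3$ diffeomorphism $\eta_\infty$, and*
$$\|\eta_t-\eta_\infty\|_{C^1}\le C\int_1^\infty\min(1,s/t)\,g(s)\,ds.\tag3$$
*The equation $\partial_tS+|\nabla S|^2+J=0$ with $S(1,y)=|y|^2/4$ has a global smooth solution. For $f_0\in C_c^2$, define*
$$A(t,t\eta_t(v))=t^{-d/2}(\det\eta_t'(v))^{-1/2}f_0(v).$$
*Then*
$$\|(i\partial_t+\Delta-J)(Ae^{iS})\|\le Ct^{-2}\|f_0\|_{H^2}.\tag4$$
*The constants, and bounds on the first three derivatives of $\eta_t^{\pm1}$ for $1\le t\le\infty$, depend only on $d$.*

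*Proof.* We have
$$\eta_t(v)=v-2\int_1^t(1-s/t)\,\nabla J(s,s\eta_s(v))\,ds.\tag5$$
One differentiation in $v$ gives $\|\eta_t'-1\|\le1/4$, so $\eta_t$ is a diffeomorphism. Two more differentiations bound the second and third derivatives. Letting $t\to\infty$ in these formulas gives $\eta_\infty$ and (3).

The characteristics do not cross, so $S$ exists globally, with $2\nabla S=\dot y$ along them. The definition of $A$ gives $\partial_tA+2\nabla S\cdot\nabla A+(\Delta S)A=0$. The left side of (4) therefore equals $\|\Delta A\|$, and each $y$-derivative of $A$ gains a factor $t^{-1}$. ∎

From now on, $\|u\|_s=\|\langle x\rangle^su\|$.

**Lemma 2.** *Assume (2). One can choose phases $S_a^V$ for all $V\in\mathcal X$ so that $\Omega_a^V(\psi\otimes f)$ exists whenever $\psi$ is an eigenvector of $H^a(V)$ with $\|\psi\|_2<\infty$. If $V_n\to V$, and $\psi_n\to\psi$ are corresponding unit eigenvectors with $\sup\|\psi_n\|_2<\infty$, then*
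$$\Omega_a^{V_n}(\psi_n\otimes f)\to\Omega_a^V(\psi\otimes f).$$

*Proof.* We may assume that $a$ has at least two clusters. Let $|V|$ be the largest of the seminorms of $V$ with $|\alpha|\le4$. Take a locally finite partition of unity $\chi_j\in C_c^\infty(Z_a)$, $j\geq1$. The function $g$ associated with $\chi_j(y/t)I_a(y)$ is at most $C_j|V|w(t)/t$.

Choose $T_j\ge j$, depending continuously on $|V|$, such that
$$C_j|V|\int_{T_j}^\infty w(t)\,\frac{dt}t\le\frac{2^{-j}}{10}.$$
Let $\zeta$ increase smoothly from $0$ on $(-\infty,1]$ to $1$ on $[2,\infty)$, and put
$$J(t,y)=\sum_j\zeta(t/T_j)\chi_j(y/t)I_a(y).$$
Lemma 1 applies and supplies $S_a^V$. For fixed $t$ this phase depends continuously on $V$, locally uniformly in $y$.

The following estimates are uniform when $|V|$ and $\|\psi\|_2$ are bounded. First,
$$\int_t^\infty g\le\sum_j\min\Big(2^{-j},\,C_j|V|\int_t^\infty w(s)\,\frac{ds}s\Big)\to0,$$
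so the right side of (3) tends to zero. Let $f\in C_c^\infty(Z_a)$, and take $f_0=(\det\eta_\infty')^{1/2}f\circ\eta_\infty$. Then
$$\|A(t,\cdot)-t^{-d/2}f(\cdot/t)\|\to0.$$
For large $t$, the ratio $y/t$ stays in a fixed compact subset of $Z_a$ on the support of $A$. There $J(t,y)=I_a(y)$, and
$$|I_a(x^a+y)-I_a(y)|\le C\big(t^{-1}w(t)|x^a|+t^{-2}|x^a|^2\big).$$
To see this, use the gradient bound when $|x^a|\le ct$, and boundedness of $I_a$ otherwise.

If $H^a\psi=E\psi$, it follows from (4) that
$$\|(i\partial_t-H)(e^{-itE}\psi\otimes Ae^{iS})\|\le C\big(t^{-1}w(t)+t^{-2}\big).$$
This is integrable, so $e^{itH}U_a(t)(\psi\otimes f)$ converges, uniformly in the stated sense. For fixed $t$ it depends continuously on $(V,\psi)$. Both assertions follow for our $f$, and then for all $f$ by isometry. ∎

We turn to the bound states. The next estimate is a uniform, inhomogeneous version of the argument of Froese and Herbst [8].

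**Lemma 3.** *Suppose $E_0$ is not a threshold of $H^\gamma(V_0)$. There are $R$ and a neighborhood of $(V_0,E_0)$ in $\mathcal X\times\mathbb R$ on which, for all $s\ge0$ and $u\in H^2$,*
$$\|u\|_s\le C_s\|(H^\gamma(V)-E)u\|_{s+1}+C_s\|u\|_{L^2(|x|\le R)}.\tag6$$

*Proof.* Write $L=H^\gamma(V)-E$. At $(V_0,E_0)$ we have $\|(1-\Pi)u\|_{H^2}\le C\|Lu\|$. A compact self-adjoint operator is bounded above by any given positive constant plus $C1_{|x|\le R}$, for suitable $C$ and $R$. Thus (B) yields
$$c\|u\|^2\le\langle u,Bu\rangle+C\|Lu\|^2+C\|u\|^2_{L^2(|x|\le R)}.\tag7$$
With adjusted constants, (7) persists on a neighborhood, since $L$ and $B$ change by small bounded operators.

Let $D=\frac12(x\cdot\nabla+\nabla\cdot x)$. If $u\in H^2$ and $\|Lu\|_1<\infty$, then
$$\langle u,Bu\rangle=2\operatorname{Re}\langle Lu,Du\rangle.\tag8$$
For compactly supported $u$ this is the identity $[L,D]=B$. The general case follows by cutting off.

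Let $f=Lu$, with $\|f\|_{s+1}<\infty$. For $0<\delta<\varepsilon<1$, set
$$F=\frac s2\log\frac{1+\varepsilon^2|x|^2}{1+\delta^2|x|^2},\qquad u_F=e^Fu.$$
Then $\nabla F=hx$, where $h\ge0$ and $h=O(|x|^{-4})$ for fixed $\delta$. A computation gives
$$Lu_F=e^Ff-2hDu_F+qu_F,\qquad q=|\nabla F|^2-x\cdot\nabla h.$$
Uniformly in $\delta$, we have $|x|h\le C_s\varepsilon$ and $h+|q|+|x\cdot\nabla q|\le C_s\varepsilon^2$. For small $\varepsilon$, ellipticity therefore gives
$$\|u_F\|_{H^1}\le C(\|u_F\|+\|e^Ff\|),\qquad\|Lu_F\|\le C_s\varepsilon\|u_F\|+C\|e^Ff\|.$$

Apply (8) to $u_F$. The term containing $h$ is nonpositive, and $2\operatorname{Re}\langle qu_F,Du_F\rangle=-\langle u_F,(x\cdot\nabla q)u_F\rangle$. Hence
$$\langle u_F,Bu_F\rangle\le C_s\varepsilon^2\|u_F\|^2+C\|e^Ff\|_1\|u_F\|_{H^1}.$$
Insert these bounds in (7) for $u_F$. Fix $\varepsilon$ small enough to absorb the terms $C_s\varepsilon^2\|u_F\|^2$, and let $\delta\to0$. ∎

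Fix $\gamma$ and a compact interval $\Lambda$. Let $\mathcal O_\Lambda$ be the set of $V$ for which $H^\gamma(V)$ has no threshold in $\Lambda$. Let $n_\Lambda(V)$ count its eigenvalues in $\Lambda$, with multiplicity.

**Lemma 4.** (a) *Let $V_n\to V$ and $H^\gamma(V_n)\psi_n=E_n\psi_n$, with $\|\psi_n\|=1$. Suppose $E_n\to E$, and $E$ is not a threshold of $H^\gamma(V)$. Then each $\|\psi_n\|_s$ is bounded for large $n$, and a subsequence converges to a unit eigenvector with eigenvalue $E$.*

(b) *The set $\mathcal O_\Lambda$ is open, and $n_\Lambda$ is finite and upper semicontinuous on it.*

*Proof.* Part (a) follows from (6), the $H^2$ bound given by the equation, and Rellich's theorem. Applied to orthonormal families, it gives the assertions about $n_\Lambda$.

For openness, let $V_n\to V$, and let $E_n\in\Lambda$ be a threshold of $H^\gamma(V_n)$. Along a subsequence, $E_n$ is a sum of eigenvalues of the clusters of one fixed partition. The summands are bounded below, hence bounded, and we may assume they converge. By (a), each limit is an eigenvalue or a threshold of its cluster. Their sum is then a threshold of $H^\gamma(V)$ in $\Lambda$. ∎

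**Lemma 5.** *For generic $V\in\mathcal X$, no $H^\gamma(V)$ has an eigenvalue at a threshold. The same holds for generic $V\in\mathcal Y$.*

*Proof.* Fix $\gamma$ and a partition $b$ of it into at least two clusters. Let $k$ be the number of pairs in $\gamma$. For $R\in\mathbb N$, let $\mathcal F_R$ be the set of $V$ with the following property. The operators $H^\gamma$ and $H^b$ have eigenvectors $\psi$ and $\phi$ with a common eigenvalue in $[-R,R]$. Both have norm at most $1$, and squared norm at least $1-1/(4k)$ on $\{|x|\le R\}$.

Weak compactness and Rellich's theorem show that $\mathcal F_R$ is closed. It suffices to show that it has no interior.

Let $W\in\mathcal Y$ have all components equal to $e^{-|x|^2/\ell^2}$. Write $W^\gamma$ and $W^b$ for the potentials it contributes to $H^\gamma$ and $H^b$. Take $\ell$ so large that $W^\gamma\ge k-\frac14$ on $\{|x|\le R\}$. Since $W^b\le k-1$, vectors as above satisfy
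$$\frac{\langle\psi,W^\gamma\psi\rangle}{\|\psi\|^2}\ge k-\frac12,\qquad\frac{\langle\phi,W^b\phi\rangle}{\|\phi\|^2}\le k-1.\tag9$$

Suppose $V+\lambda W\in\mathcal F_R$ for uncountably many $\lambda$, with data $E_\lambda,\psi_\lambda,\phi_\lambda$. By separability there are $\lambda$ and $\lambda_n\ne\lambda$ with $(\psi_{\lambda_n},\phi_{\lambda_n})\to(\psi_\lambda,\phi_\lambda)$. The eigenvalue equations give
$$\frac{\langle\psi_{\lambda_n},W^\gamma\psi_\lambda\rangle}{\langle\psi_{\lambda_n},\psi_\lambda\rangle}=\frac{E_{\lambda_n}-E_\lambda}{\lambda_n-\lambda}=\frac{\langle\phi_{\lambda_n},W^b\phi_\lambda\rangle}{\langle\phi_{\lambda_n},\phi_\lambda\rangle}.$$
In the limit this contradicts (9). ∎

Call an eigenvalue of $H^\gamma(V)$ *stable* if it is interior to a compact interval $\Lambda$ containing no threshold and no other eigenvalue, and $n_\Lambda$ is constant near $V$ in $\mathcal X$. Call $V$ *regular* if all eigenvalues of all $H^\gamma(V)$ are stable. We need short-range potentials that are regular, so their eigenvalues must survive long-range perturbations.

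**Lemma 6.** *A generic $V\in\mathcal X$ is regular. The regular elements of $\mathcal Y$ are dense in $\mathcal X$.*

*Proof.* Let $\mathcal Z$ be $\mathcal X$ or $\mathcal Y$. An upper semicontinuous function with values in the nonnegative integers is locally constant on a dense open set. Apply this to $n_\Lambda$ on $\mathcal O_\Lambda\cap\mathcal Z$, for all $\gamma$ and all $\Lambda$ with rational endpoints.

Together with Lemmas 4 and 5, this gives the following for generic $V_0\in\mathcal Z$. Each eigenvalue of each $H^\gamma(V_0)$ is interior to an interval $\Lambda$ free of thresholds and other eigenvalues, and $n_\Lambda$ has a constant value $m$ near $V_0$ in $\mathcal Z$. For $\mathcal Z=\mathcal X$ this is the first assertion. For $\mathcal Z=\mathcal Y$, we must extend the constancy to a neighborhood in $\mathcal X$.

By Lemma 4, $V_0$ has a convex open neighborhood $\mathcal U\subset\mathcal O_\Lambda$ in $\mathcal X$ on which $n_\Lambda\le m$ and neither endpoint of $\Lambda$ is an eigenvalue. Take $V_1\in\mathcal U\cap\mathcal Y$, and put $V_\lambda=(1-\lambda)V_0+\lambda V_1$. Let
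$$\lambda_*=\sup\{\lambda\le1:n_\Lambda(V_{\lambda'})=m\text{ for }0\le\lambda'\le\lambda\}.$$
Then $\lambda_*>0$, and $n_\Lambda(V_{\lambda_*})=m$ by semicontinuity.

Use (C) to surround these $m$ eigenvalues by small discs that meet the real axis inside $\Lambda$ and whose closures contain no other spectrum of $H^\gamma_\theta(V_{\lambda_*})$. For $\lambda$ near $\lambda_*$, the Riesz projection $\Pi_\lambda$ for these discs has rank $m$ and is analytic in $\lambda$. Thus
$$p(\lambda)=\operatorname{Im}\operatorname{tr}\big(H^\gamma_\theta(V_\lambda)\Pi_\lambda\big)$$
is real analytic.

Just to the left of $\lambda_*$, the $m$ eigenvalues of $H^\gamma(V_\lambda)$ in $\Lambda$ lie in the discs, by Lemma 4(a). So $p=0$ there, and hence on both sides of $\lambda_*$. All eigenvalues of $H_\theta^\gamma(V_\lambda)$ have nonpositive imaginary part, so those in the discs are real. By (C), $n_\Lambda(V_\lambda)=m$ near $\lambda_*$.

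It follows that $\lambda_*=1$ and $n_\Lambda(V_1)=m$. Since $\mathcal Y$ is dense in $\mathcal X$, upper semicontinuity gives $n_\Lambda=m$ throughout $\mathcal U$. ∎

The category argument is now short.

*Proof of Theorem 1.* For $V\in\mathcal X$, let $Q(V)$ project onto the closed span of all the vectors $\Omega_a^V(\psi\otimes f)$ supplied by Lemma 2, the one-cluster partition included. We claim that
$$Q(V_n)\to1\ \text{strongly whenever }V_n\to V_0\text{ in }\mathcal X\text{ and }V_0\in\mathcal Y\text{ is regular}.\tag{10}$$

By Lemma 3, all eigenvectors of all $H^\gamma(V_0)$ decay rapidly. So the limits (1) exist at $V_0$ with the phases of Lemma 2. They are complete, by (A) and independence of the phases. It therefore suffices to test (10) on $u=\Omega_a^{V_0}(\psi\otimes f)$, where $\psi=\bigotimes_{\gamma\in a}\psi_\gamma$ is a product of eigenvectors.

For each $\gamma\in a$, choose an orthonormal basis of eigenvectors of $H^\gamma(V_n)$ for the eigenvalues near that of $\psi_\gamma$. By stability and Lemma 4(a), any subsequence has a further subsequence along which these bases converge, with bounded weighted norms, to a basis of the eigenspace containing $\psi_\gamma$. Expand $\psi$ in products of the limiting basis vectors. Lemma 2 then exhibits $u$ as a limit of vectors in $\operatorname{Ran}Q(V_n)$. This proves (10).

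Let $(u_k)$ be dense in $L^2(X)$. By (10) and Lemma 6, the interior of each set
$$\{V\in\mathcal X:\|u_k-Q(V)u_k\|<1/l\},\qquad k,l\in\mathbb N,$$
is dense. Hence $Q(V)=1$ for generic $V$. By Lemma 5, a generic $V$ also has no threshold eigenvalues. Lemmas 2 and 3 then show that the limits (1) exist on their whole domains, and $Q(V)=1$ says that they are complete. ∎

For the converse, we add many weak bumps whose deflections accumulate.

*Proof of Theorem 2.* Write $0$ for the partition into single particles. Fix $v_0\in Z_0$, and $\chi\in C_c^\infty(Z_0)$ equal to $1$ near $v_0$. Choose $\omega(x)=\omega_0(x_1-x_2)$, with real $\omega_0\in C_c^\infty(\mathbb R^\nu\setminus\{0\})$, such that
$$\Gamma:=\int_0^\infty\nabla\omega(tv_0)\,dt\ne0.$$
Since $\nu\ge2$, we can take $\omega_0$ to be a nonnegative radial bump times a nonzero linear function vanishing at $(v_0)_1-(v_0)_2$.

The failure of (2) means that $\sum_jw(e^j)=\infty$. Given $\delta,\varepsilon>0$ and a large $j_0$, there is therefore a finite sum
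$$W(x)=\sum_{j\ge j_0}b_j\,\omega(e^{-j}x),\qquad0\le b_j\le\varepsilon w(e^j),\qquad\sum b_j=\delta.$$
Each seminorm of $W$ is $O(\varepsilon)$. For $J(t,y)=\chi(y/t)W(y)$, the $j$th term contributes only when $t\asymp e^j$. Thus $\int g\le C\delta$, with $C$ independent of the $b_j$.

Let $K=\{v:|v-v_0|\le\delta^2\}$. For $v\in K$, formula (5) gives
$$\eta_t(v)=v_0+O(\delta),\qquad\eta_\infty(v)=v_0-2\delta\Gamma+O(\delta^2).$$
Fix $\delta$ so small that, for all such $W$, Lemma 1 applies, $\chi=1$ on every $\eta_t(K)$, and $\eta_\infty(K)\cap K=\emptyset$.

For a unit vector $u$ and $T\in\mathbb N$, the set
$$\mathcal F=\{V:\|1_K(x/t)e^{-itH(V)}u\|\ge\tfrac9{10}\text{ for all }t\ge T\}$$
is closed. Suppose it has interior. The interior then contains a family $V_0$ of compactly supported potentials. With the wave operators of (A), we get $\|1_K\Omega_0^*u\|\ge\frac9{10}$. So some $f\in C_c^\infty$ supported in $K$ satisfies $\|u-\Omega_0f\|<\frac12$.

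Fix $t_1$ so large that three conditions hold:

- $\|e^{-it_1H(V_0)}u-U_0(t_1)f\|<0.6$;
- the integral of the right side of (4) over $[t_1,\infty)$, with $f_0=f$, is less than $0.1$;
- $V_0$ vanishes on $t\operatorname{supp}\chi$ for $t\ge t_1$.

Then choose $\varepsilon$ and $j_0$ so that $V_0+W\in\mathcal F$, $t_1\|W\|_\infty<0.1$, and $J=0$ for $t\le t_1$.

The function $Ae^{iS}$ of Lemma 1 equals $U_0(t_1)f$ at time $t_1$. At later times, $J=V_0+W$ on its support. Duhamel's formula gives
$$\|e^{-itH(V_0+W)}u-Ae^{iS}\|<0.8\qquad(t\ge t_1).$$
For large $t$, the amplitude $A$ vanishes on $tK$. This contradicts $V_0+W\in\mathcal F$.

So $\mathcal F$ is nowhere dense. Let $T$ range over $\mathbb N$, and $u$ over a countable dense subset of the unit sphere. ∎

In the last proof, rapidly oscillating pair potentials placed around a cycle of particles imitate an arbitrary $N$-body perturbation.

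*Proof of Theorem 3.* Suppose a regular $V$ has an embedded eigenvalue. By (D) it lies strictly above $\Sigma$, which depends continuously on $V$. All nearby potentials then have an embedded eigenvalue. By Lemma 6, it suffices to reach a contradiction when $V\in\mathcal Y$ is regular and $H^\gamma(V)$ has an eigenvalue $E>\Sigma$. We may take $\gamma$ to contain all the particles.

Let $L=H-E$, let $P$ project onto $\ker L$, and let $\mathcal S$ be the Schwartz space of $X$. Lemma 3 and elliptic regularity give $\ker L\subset\mathcal S$. Moreover,
$$\|u\|_s\le C_s\|Lu\|_{s+1}\qquad(u\in H^2,\ Pu=0).\tag{11}$$
Otherwise a normalized sequence of counterexamples would tend weakly to zero in $H^2$, hence to zero locally in $L^2$, contradicting (6). By (11) and elliptic regularity, $\mathcal R=L\mathcal S$ is closed in $\mathcal S$, and $L^{-1}:\mathcal R\to\mathcal S\cap\ker P$ is continuous.

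Let $W_z=\sum z_jW_j$ be a finite linear family of real $C_c^\infty$ pair potentials, with $z$ small and real. By stability and Lemma 4, $P$ maps the span of the eigenvectors of $H+W_z$ with eigenvalues near $E$ bijectively onto $\ker L$. The inverse $\Psi_z:\ker L\to\mathcal S$ stays bounded as $z\to0$. Since its range is invariant under $H+W_z$,
$$L\Psi_z=\Psi_zPW_z\Psi_z-W_z\Psi_z.\tag{12}$$

It follows that $\Psi_z$ has an asymptotic Taylor series in $\mathcal S$. First, (12) gives $\Psi_z=\Psi_0+O(|z|)$. An expansion to order $r$ gives one to order $r+1$ for the right side of (12). Its coefficients lie in $\mathcal R$, because $\mathcal R$ is closed, and so we may apply $L^{-1}$.

Thus (12) holds for formal power series, where we may also allow complex $W_j$ by a linear substitution. Let $\Psi^\sigma$ be the coefficient of $\prod_{j\in\sigma}z_j$. For $\sigma\ne\emptyset$ we have $P\Psi^\sigma=0$ and
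$$L\Psi^\sigma=-\sum_{j\in\sigma}W_j\Psi^{\sigma\setminus j}+\sum_{\emptyset\ne\tau\subseteq\sigma}\Psi^{\sigma\setminus\tau}M^\tau,\qquad M^\tau=\sum_{j\in\tau}PW_j\Psi^{\tau\setminus j}.\tag{13}$$

Fix a nonzero $\xi\in\mathbb R^\nu$ and functions $\rho_j\in C_c^\infty(\mathbb R^\nu)$. With $x_{N+1}=x_1$, take
$$W_j=\rho_j(x_j-x_{j+1})\,e^{i\lambda\xi\cdot(x_j-x_{j+1})},\qquad1\le j\le N.$$
Write $\prod_{j\in\sigma}W_j=\rho_\sigma(x)e^{i\lambda k_\sigma\cdot x}$. The frequency $k_\sigma$ vanishes exactly when $\sigma$ is empty or full. We claim that for every proper subset $\sigma$, as $\lambda\to\infty$,
$$\lambda^{2|\sigma|}e^{-i\lambda k_\sigma\cdot x}\Psi^\sigma\to(-1)^{|\sigma|}c_\sigma\rho_\sigma\Psi_0\quad\text{in }\mathcal S,\tag{14}$$
where $c_\emptyset=1$ and $c_\sigma=|k_\sigma|^{-2}\sum_{j\in\sigma}c_{\sigma\setminus j}>0$.

Argue by induction on $|\sigma|$. Integration by parts gives $M^\tau=O(\lambda^{-\infty})$ in (13), so only the first sum matters. Also,
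$$e^{-i\lambda k_\sigma\cdot x}Le^{i\lambda k_\sigma\cdot x}=\lambda^2|k_\sigma|^2-2i\lambda k_\sigma\cdot\nabla+L.$$
A truncated Neumann series solves (13) up to any prescribed power of $\lambda^{-1}$ in any prescribed Schwartz seminorm. Its leading term is the one in (14), and its image under $P$ is $O(\lambda^{-\infty})$. Continuity of $L^{-1}$ controls its difference from $\Psi^\sigma$ and proves (14).

Now let $\sigma$ be the full set. Multiply (13) by $\lambda^{2N-2}$ and let $\lambda\to\infty$. The right side tends to a nonzero constant times $(1-P)\rho_\sigma\Psi_0$. Hence $(1-P)\rho_\sigma\psi\in\mathcal R$ for a fixed nonzero $\psi\in\ker L$.

The differences $x_j-x_{j+1}$, $j<N$, are coordinates on $X$, and the last factor of $\rho_\sigma$ can be taken equal to $1$ on the support of the others. So the products $\rho_\sigma$ span a dense subspace of $C_c^\infty(X)$. Since $\psi\ne0$ almost everywhere, the functions $\rho_\sigma\psi$ span a dense subspace for the norm $\|\cdot\|_1$. By (11) with $s=0$,
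$$\|f\|_1<\infty\ \text{ and }\ Pf=0\quad\Longrightarrow\quad f=Lu\ \text{ for some }u\in H^2.\tag{15}$$

This is incompatible with an open channel. Choose a partition $a$ with at least two clusters and a unit product eigenvector $\phi$ with $H^a\phi=\Sigma\phi$. By regularity of $V$, it is a Schwartz function. Put $\kappa=\sqrt{E-\Sigma}$. Let $h\ne0$ be smooth on the unit sphere of $X_a$ and supported in $Z_a$. With $\zeta$ as in Lemma 2, set
$$v=\phi(x^a)\,\zeta(|y|)\,|y|^{-(d-1)/2}e^{i\kappa|y|}h(y/|y|).$$
Then $Lv=\phi\cdot O(\langle y\rangle^{-(d+3)/2})+I_av$, and $I_av$ decays rapidly. So $\|Lv\|_1<\infty$, and integration by parts gives $PLv=0$. By (15), $L(v-u)=0$ for some $u\in H^2$. Consequently
$$\operatorname{Im}\int\overline{(v-u)}\,\nabla(v-u)\cdot\nabla\big(\zeta(|y|/R)\big)\,dx=0.$$
For large $R$, the term quadratic in $v$ equals $\kappa\|h\|^2>0$, while the other terms are $O(R^{-1/2})$. This is the required contradiction. ∎
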